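# Finite-time blow-up for the focusing NLS without symmetry or finite variance: the mass-critical case and the range $s_c\ge 1/2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every negative-energy solution of the focusing nonlinear Schrödinger equation blows up in finite time when the critical index satisfies $s_c=0$ or $s_c\ge1/2$. No symmetry or spatial decay is assumed. Together with recent work of Yang and Liu–Yang on $0<s_c\le1/2$, this removes the finite-variance hypothesis from Glassey's theorem in every dimension $d\ge2$. For $1/2\le s_c<1$ we also prove the Holmer–Roudenko blow-up conjecture and complete the classification of solutions at the ground-state threshold.

## 1. Introduction

Consider
$$i\partial_tu+\Delta u+|u|^{p-1}u=0\quad\text{on }I\times\mathbb R^d,\qquad s_c=\frac d2-\frac2{p-1}\ge0,\tag{1.1}$$
with mass $M=\|u\|_2^2$ and energy $E=\frac12\|\nabla u\|_2^2-\frac1{p+1}\|u\|_{p+1}^{p+1}$.

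For $s_c\le1$, a *solution* is the usual maximal $H^1$ solution. For $s_c>1$, it is any solution in $C(I;H^1\cap L^{p+1})$ that conserves $M$ and $E$ and obeys the local conservation laws (2.1).

When $0<s_c<1$, let $Q$ be the ground state of $\Delta Q-Q+Q^p=0$. With $\varsigma=(1-s_c)/s_c$, the expected blow-up region is
$$M^\varsigma E\le M(Q)^\varsigma E(Q),\qquad M^\varsigma\|\nabla u(0)\|_2^2>M(Q)^\varsigma\|\nabla Q\|_2^2.\tag{1.2}$$

### Previous results

- Glassey [G] proved finite-time blow-up for $E<0$ when $|x|u(0)\in L^2$. Ogawa and Tsutsumi treated radial data for $d\ge2$, $p\le5$ [OT1], and all data for $d=1$, $p=5$ [OT2].
- For $s_c=0$ and $d\ge2$, Merle and Raphaël [MR] removed both hypotheses for masses slightly above the ground-state mass.
- For general data, [HR, DWZ, GI] give an alternative: blow-up in finite time, or unbounded growth in infinite time. Holmer and Roudenko [HR] conjectured that the latter does not occur below the threshold.
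- Yang [Y] proved this conjecture for $d=p=3$. Liu and Yang [LY, Theorem 1.1] proved that $I$ is bounded whenever $d\ge2$, $0<s_c\le1/2$ and both inequalities in (1.2) are strict. Their key estimate fails for $s_c>1/2$ [LY, Remark 3.3].
- At equality in the first condition of (1.2), Duyckaerts–Roudenko [DR] and Campos–Farah–Roudenko [CFR] constructed a solution $Q^+$ that converges to $e^{it}Q$ as $t\to+\infty$ and blows up in finite negative time. They showed that it is the only exception to blow-up in both directions *among radial or finite-variance solutions*. The same restriction appears in Zhou's classification for the generalized Hartree equation [Z], which prompted this work.

### New results

**Theorem 1.** Let $s_c=0$. Every solution with $E<0$ satisfies $|I|\le C(d,M)/|E|$. The same holds for the mass-critical Hartree equation $i\partial_tu+\Delta u+(|x|^{-2}*|u|^2)u=0$, $d\ge3$, with its own energy.

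**Theorem 2.** Let $s_c\ge1/2$. Every solution with $E<0$ has bounded lifespan. After scaling to $M=1$,
$$|I|\le C(d,p)\big(|E|^{-1/2}+|E|^{-1/3}\big).$$

**Theorem 3.** Let $1/2\le s_c<1$, and let $u$ satisfy (1.2). Then either $u$ blows up in finite time in both directions, or $u=Q^+$ up to scaling, translations, phase rotation and time reversal.

Theorem 1 includes the cubic equation on $\mathbb R^2$, and Theorem 2 includes the energy-critical equations. The threshold case of Theorem 3 is new even for $d=p=3$. Combining Theorems 1 and 2 with [LY] gives the following.

**Corollary.** For $d\ge2$ and $0\le s_c\le1$, every $H^1$ solution of (1.1) with negative energy blows up in finite time in both directions.

We do not treat the exact threshold for $s_c<1/2$, or the intercritical Hartree equations of [Z].

### Method

From [Y] we take the idea of a bounded virial multiplier that depends on the solution. The multiplier there is built from one-dimensional marginals. Our two constructions are different, and their proofs do not use [Y, LY].

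For $s_c=0$ we replace the variance by a Moreau–Yosida envelope for the quadratic transport cost (compare [AGS]). Its optimal map is quasiconformal, and its derivative degenerates quadratically wherever mass concentrates.

For $s_c\ge1/2$ we build a bounded field $X$ with $\operatorname{Sym}\nabla X\le \mathrm{Id}$ everywhere and $\operatorname{div}X\ge4/(p-1)$ wherever the solution concentrates. These are exactly the constants for which the virial expression is bounded by $8E$.

## 2. Conservation laws

Put $G=\|\nabla u\|_2^2$ and $c_p=2(p-1)/(p+1)$. The quantities
$$\rho=|u|^2,\quad j=2\operatorname{Im}(\bar u\nabla u),\quad S=4\operatorname{Re}(\nabla u\otimes\nabla\bar u),\quad\Pi=c_p|u|^{p+1}$$
satisfy, in distributions,
$$\partial_t\rho+\operatorname{div}j=0,\qquad\partial_tj+\operatorname{div}S=\nabla(\Delta\rho+\Pi).\tag{2.1}$$

Fix a compact interval $I_0\subset I$. **From now on $\rho,j,S,\Pi$ denote the convolutions of these quantities with the probability density $c\,\varepsilon^{-d}\langle x/\varepsilon\rangle^{-d-1}$.** They still satisfy (2.1), and they lie in $C_t(L^1\cap L^\infty)$ together with all their spatial derivatives. Also $\rho>0$ and $|\nabla^n\rho|\le C_{n,\varepsilon}\rho$. The parameter $\varepsilon$ is always chosen last, and $o(1)$ refers to $\varepsilon\to0$, uniformly on $I_0$.

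Set $a=\sqrt\rho$, $v=j/\rho$ and $\tilde v=\nabla\rho/\rho$, so that $\rho\,\tilde v\otimes\tilde v=4\nabla a\otimes\nabla a$. Then
$$S\ge\rho\,v\otimes v+\rho\,\tilde v\otimes\tilde v.\tag{2.2}$$
This is an identity before convolution, and the inequality survives by Cauchy–Schwarz. Moreover,
$$\int\operatorname{tr}S=4G,\qquad4G-\frac4{p-1}\int\Pi=8E,\qquad\|\Pi-c_pa^{p+1}\|_1=o(1).\tag{2.3}$$

We write $d^\times r=dr/r$. We fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$.

## 3. The mass-critical case

Notation introduced in this section is local to it. Implicit constants depend only on $d$. The small constants $\beta,\kappa>0$ will also depend only on $d$. The constants $c_M,C_M$ may depend on $d,\beta,\kappa,M$, but not on $\varepsilon$, $I_0$ or the cutoff $\ell_0\in(0,1)$ below.

### 3.1. An interaction energy that ignores light clusters

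Let $g(y)=(1+|y|^2)^{-1}$, $g_\ell=g(\cdot/\ell)$ and $\alpha=\beta/M$. For a positive measure $\nu$ of mass $M$, define
$$m_\ell=g_\ell*\nu,\qquad A_\ell=\beta\int_\ell^1\chi(m_{\ell'}/\kappa)\,(\ell'/\ell)^{1/2}\,d^\times\ell',\qquad\zeta_\ell=\chi(A_\ell),$$
with $A_\ell=0$ for $\ell\ge1$. Put
$$W(\nu)=-\alpha\int_{\ell_0}^1\ell^{4/3}\int m_\ell\,\zeta_\ell\,d\nu\,d^\times\ell.$$
Then $-M\le W\le0$, and $W$ is continuous under narrow convergence.

Both $m_\ell$ and $\zeta_\ell$ are nondecreasing in $\ell$, while $\ell^{1/2}A_\ell$ is nonincreasing. Also $\ell^n|\nabla^ng_\ell|\lesssim g_\ell$. Hence, for $1\le n\le3$,
$$\ell^n|\nabla^nA_\ell|\lesssim\beta,\qquad\ell^n|\nabla^n\zeta_\ell|\lesssim\beta\,1_{\{A_\ell\le2\}}\le\beta\,\zeta_{4\ell},\qquad\ell\partial_\ell\zeta_\ell\ge\tfrac12|\chi'(A_\ell)|.\tag{3.1}$$

The first variation of $W$ at $\nu$ is the smooth function
$$\phi(y)=-\alpha\int_{\ell_0}^1\ell^{4/3}\int g_\ell(y-z)\,[\zeta_\ell(y)+\zeta_\ell(z)+e_\ell(z)]\,d\nu(z)\,d^\times\ell,$$
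where
$$e_\ell=\frac\beta\kappa\,\chi'(m_\ell/\kappa)\int_{\ell_0}^\ell(\ell'/\ell)^{5/6}\,m_{\ell'}\,\chi'(A_{\ell'})\,d^\times\ell'.$$
Where $e_\ell\ne0$ we have $m_{\ell'}\le m_\ell\le2\kappa$. Thus (3.1) gives $0\le e_\ell\lesssim\beta\zeta_\ell$, and also $|\nabla\phi|\lesssim1$. Define
$$U(y)=1+\alpha\int_{\ell_0}^\infty\ell^{-2/3}\int g_\ell(y-z)\,[\zeta_\ell(y)+\zeta_\ell(z)]\,d\nu(z)\,d^\times\ell.$$

**Lemma 3.1.** If $\beta$ is small, then:

1. $\mathrm{Id}+\nabla^2\phi\approx U\,\mathrm{Id}$ as quadratic forms.
2. $|\nabla^3\phi|\le C_MU^{5/2}$.
3. If $\nu(B(y,\ell))\ge4\kappa$, then $U(y)\ge c_M\max(\ell,\ell_0)^{-2/3}$.

*Proof.* (1) Let $h>0$ and $T=|y|/h$, and regard $g$ as a function of the radius. The matrix $-\int_h^\infty\ell^{4/3}\nabla^2g_\ell(y)\,d^\times\ell$ has tangential and radial eigenvalues
$$|y|^{-2/3}N\quad\text{and}\quad|y|^{-2/3}\Big(\tfrac13N+T^{-1/3}|g'(T)|\Big),\qquad N=\int_0^T|g'(r)|\,r^{-4/3}dr.$$
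Both are comparable to $(h+|y|)^{-2/3}$, and so is $\int_h^\infty\ell^{-2/3}g_\ell(y)\,d^\times\ell$.

The function $\ell\mapsto1_{\ell\ge\ell_0}[\zeta_\ell(y)+\zeta_\ell(z)]$ is nondecreasing, so it is a superposition of indicators of half-lines. Therefore
$$-\alpha\int_{\ell_0}^\infty\ell^{4/3}\int\nabla^2g_\ell(y-z)\,[\zeta_\ell(y)+\zeta_\ell(z)]\,d\nu(z)\,d^\times\ell\approx(U-1)\,\mathrm{Id}.$$
This differs from $\nabla^2\phi$ by $O(\beta U)$. Indeed, the scales $\ell\ge1$ contribute $O(\beta)$. The terms containing $e_\ell$ or a derivative of $\zeta_\ell$ contribute $O(\beta U)$ by (3.1).

(2) We first show that, for $\ell_0\le\ell\le1$,
$$A_\ell(z)\le2\quad\Longrightarrow\quad U(y)\ge c_M(\ell+|y-z|)^{-2/3}\ \text{ for all }y.\tag{3.2}$$
Let $L=(1+2/\beta)^2$. If $L\ell\ge1$, then (3.2) follows from $U\ge1$. Otherwise $m_{L\ell}(z)\ge\kappa$, since the contrary would give $A_\ell(z)\ge4$. For $\ell'\ge L\ell+|y-z|$ we then have $m_{\ell'}(y)\gtrsim\kappa$ and $A_{\ell'}(y)\le2L^{-1/2}+C\beta\le1$. Integrating over these $\ell'$ proves (3.2).

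Put $h=U(y)^{-3/2}$. A pair $(\ell,z)$ contributes to $\nabla^3\phi(y)$ only if $A_\ell(y)\le2$ or $A_\ell(z)\le2$. In both cases $\ell+|y-z|\ge c_Mh$, by (3.2). Hence
$$|\nabla^3\phi(y)|\le C_M\int_0^\infty\ell^{-5/3}\min(1,\ell^2/h^2)\,d^\times\ell\le C_Mh^{-5/3}.$$

(3) For every $\ell'\ge\ell$ we have $m_{\ell'}(y)\ge2\kappa$, and hence $\zeta_{\ell'}(y)=1$. Insert this into the definition of $U$. ∎

### 3.2. The substitute for the variance

Define
$$F(t)=\inf_\pi\Big\{\frac12\int|x-y|^2\,d\pi+W(\nu)\Big\}\in[-M,0].$$
Here $\pi$ ranges over positive measures on $\mathbb R^{2d}$ with first marginal $\rho(t)\,dx$, and $\nu$ is the second marginal. Minimizing sequences are tight, so a minimizer exists.

Varying $y$ to $y+h\,\vartheta(x,y)$, with $\vartheta$ a compactly supported field, gives $x=y+\nabla\phi(y)$ $\pi$-almost everywhere. By Lemma 3.1(1), $\pi$ is therefore carried by the graph of the diffeomorphism
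$$\Psi=(\mathrm{id}+\nabla\phi)^{-1}.$$
The field $X=x-\Psi(x)$ is uniformly bounded. Using the optimal map at one time as a competitor at another shows that $F$ is continuous.

Let $\omega=\operatorname{div}\Psi\approx1/(U\circ\Psi)$. Lemma 3.1 gives
$$\nabla\Psi\approx\omega\,\mathrm{Id},\qquad\omega\lesssim1,\qquad|\nabla\omega|\lesssim\omega^3\,|\nabla^3\phi|\circ\Psi\le C_M\sqrt\omega.\tag{3.3}$$

**Lemma 3.2.** If $\ell_0$ is small enough, depending on $u$ and $I_0$, then
$$\int\omega\,a^{2+4/d}\le C\kappa^{2/d}\int\omega|\nabla a|^2+C_M.$$

*Proof.* Put $r(x)=c_*\sqrt{\omega(x)}$, with $c_*=c_*(M)$ small. By (3.3), $r$ is $\frac1{10}$-Lipschitz. We claim that $B(x,r(x))$ has $\rho$-mass less than $4\kappa$.

Suppose not. The map $\Psi$ sends this ball into $B(\Psi(x),\ell)$ with $\ell=Cc_*\omega(x)^{3/2}$. Lemma 3.1(3) then gives
$$\omega(x)\le C_M\max\big(c_*^{2/3}\omega(x),\ \ell_0^{2/3}\big).$$
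For small $c_*$ this forces $r(x)\le C_M\ell_0^{1/3}$. That is impossible for small $\ell_0$, because the densities $\rho(t)$ are uniformly integrable, uniformly in $t\in I_0$ and $\varepsilon$.

Choose balls $B_i=B(x_i,r(x_i))$ with overlap bounded in terms of $d$, such that the balls $\frac12B_i$ cover $\mathbb R^d$. On $B_i$ we have $\omega\approx\omega(x_i)$, and the Gagliardo–Nirenberg inequality gives
$$\int_{B_i}a^{2+4/d}\lesssim\kappa^{2/d}\int_{B_i}\big(|\nabla a|^2+r(x_i)^{-2}a^2\big).$$
Multiply by $\omega(x_i)$ and sum. ∎

### 3.3. Proof of Theorem 1

Fix an interior time $t$ of $I_0$. The field $v$ is $C^1$ and $\rho|v|$ is integrable. By [AGS, Proposition 8.1.8], its flow $\gamma_h$ from time $t$ to $t+h$ exists almost everywhere and transports $\rho(t)$ to $\rho(t+h)$.

Use $(\gamma_{\pm h},\Psi)_\#\rho(t)$ as competitors at times $t\pm h$. Their second marginal is unchanged, so
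$$F(t+h)+F(t-h)-2F(t)\le\int\rho(t)\Big[X\cdot(\gamma_h+\gamma_{-h}-2x)+\tfrac12|\gamma_h-x|^2+\tfrac12|\gamma_{-h}-x|^2\Big].$$
The acceleration $\mathbf a=\partial_tv+v\cdot\nabla v$ satisfies
$$\rho\,\mathbf a=-\operatorname{div}(S-\rho\,v\otimes v)+\nabla(\Delta\rho+\Pi).$$
Both $\rho|\mathbf a|$ and $\rho|v|^2$ are continuous and bounded by $C_\varepsilon(\rho+\operatorname{tr}S+\Pi)$. Their integrals are therefore continuous in time. Pointwise convergence together with convergence of norms gives, as $h\to0$,
$$\dot\gamma_h\to v(t)\ \text{ in }L^2(\rho(t)),\qquad\ddot\gamma_h\to\mathbf a(t)\ \text{ in }L^1(\rho(t)).$$

The upper symmetric second derivative of $F$ thus satisfies
$$\begin{aligned}\overline{D^2}F&\le\int\rho|v|^2+\int\nabla X:(S-\rho\,v\otimes v)+\int\nabla\operatorname{div}X\cdot\nabla\rho-\int\Pi\operatorname{div}X\\&\le8E-4\int\nabla\Psi(\nabla a,\nabla a)-2\int a\,\nabla\omega\cdot\nabla a+c_p\int\omega\,a^{2+4/d}+o(1).\end{aligned}$$
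The second line uses (2.2), (2.3) and $4/(p-1)=d$. By (3.3) and Lemma 3.2 with $\kappa$ small, we obtain $\overline{D^2}F\le8E+C_M$.

Rescale $u$, preserving its mass, so that $E=-C_M$. By Schwarz's theorem on symmetric derivatives, $F+\frac72C_Mt^2$ is concave on $I_0$. Since $|F|\le M$, the length of $I_0$ is bounded in terms of $d$ and $M$. Scaling back proves the theorem for (1.1).

*The Hartree equation.* Here $\nabla\Pi$ is replaced by the convolution of $2|u|^2\nabla V$, where $V=|x|^{-2}*|u|^2$. By Hardy's inequality, $V$ is bounded and $|u|^2\nabla V\in C_tL^1$. The nonlinear contribution to $\overline{D^2}F$ becomes
$$-2\iint\frac{(X(x)-X(y))\cdot(x-y)}{|x-y|^4}\,\rho(x)\rho(y)\,dx\,dy+o(1).$$
The identity part of $X=x-\Psi$ combines with $4G$ to give $8E$. By (3.3), the rest is at most
$$C\iint\frac{\omega(x)\rho(x)\rho(y)}{|x-y|^2}\,dx\,dy+C_M.$$
Pairs with $|x-y|\ge r(x)/4$ contribute at most $C_M$. Every other pair lies in a common ball $B_i$. Hardy's inequality on $B_i$ bounds their total contribution by $C\kappa\int\omega|\nabla a|^2+C_M$, and we conclude as before. ∎

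## 4. A multiplier for $s_c\ge1/2$

Set
$$k=2s_c\ge1,\qquad q=d-k=\frac4{p-1}.$$
By scaling we fix the mass: $M=1$ for Theorem 2, and $M=M(Q)$ for Theorem 3.

The construction has two parameters, $b\ge d+3$ and a small $\theta>0$. We put
$$b_1=b+q,\qquad\lambda=(b+d)^{-2},\qquad R=\exp(\theta^{-3/2}).$$
Implicit constants may depend on $d,p,b$, but not on $\theta$, $\varepsilon$ or $u$.

For $r>0$ let $P_r(x)=c\,r^b(r^2+|x|^2)^{-(d+b)/2}$, normalized to have integral one. This is a Poisson kernel of the type used in [CS]. With
$$D=r\partial_r,\qquad\partial=(r\nabla,D),\qquad\mathcal L=r^2\Delta+D^2-bD,$$
we have $\mathcal LP=0$, $|\partial^nP|\lesssim P$ and $-d\le DP/P\le b$. Define the following functions of $(x,r)$, at each time:
$$f=P_r*\rho,\qquad\eta=R^kr^qf,\qquad l=\log(1+\eta),\qquad s=\frac\eta{1+\eta},$$
$$\xi=-r^2\nabla l,\qquad\sigma=b_1s-Dl,\qquad\tau=\sigma+\lambda|\partial l|^2,\qquad\omega=\exp\Big(-\theta\int_r^\infty\tau\,d^\times r'\Big).$$
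Write $\omega_0=\omega(\cdot,0)$. The multiplier and the virial functional are
$$X=\theta\int_0^\infty\omega\,\xi\,d^\times r,\qquad\mathsf A=\operatorname{Sym}\nabla X,\qquad\mathcal V=\int X\cdot j.$$
The function $\eta$ measures critical concentration at scale $r$. The weight $\omega$ records how much room is left in the constraint $\mathsf A\le\mathrm{Id}$ after the scales above $r$ have been used.

### Elementary bounds

Since $-k\le D\eta/\eta\le b_1$, we have, for $n\ge1$,
$$0\le\sigma\le\tau\le(b+d+2)s,\qquad|\partial^nl|+|\partial^ns|+|\partial^n\tau|\lesssim s.$$
Put $z=s+\int_r^\infty(r/r')\,s(r')\,d^\times r'\le2$. Then
$$D\omega=\theta\tau\omega,\qquad|\partial^n\omega|\lesssim\theta z\omega,\qquad z\le Dz+\tau/\lambda.\tag{4.1}$$
The last inequality follows from $Ds=(1-s)Dl\ge b_1s-\sigma-s^2-(Dl)^2\ge2s-\tau/\lambda$. Multiplying it by $\theta\omega$ and integrating gives
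$$\theta\int_0^r\omega z\,d^\times r'\lesssim\omega(r).\tag{4.2}$$

Let $L=r+|x-y|$. Comparing through the scale $L$, and using $Ds\ge-ks$ and $\theta\tau\le1$, gives
$$\omega(x,r)\lesssim(L/r)\,\omega(y,r),\qquad z(x,r)\lesssim(L/r)^{k+1}z(y,r).$$
Since $b>k+2$, at each scale $r$ we get
$$P_r*\omega\lesssim\omega,\qquad P_r*(\omega z)\lesssim\omega z.\tag{4.3}$$

We also have
$$\|X\|_\infty\lesssim R.\tag{4.4}$$
For $k>1$ this follows from $|\xi|\lesssim r\min(1,(R/r)^k)$. For $k=1$ use $|\xi|\le r^2|\nabla\eta|$ and $\sup_x\int_0^\infty r^d|\nabla P_r(x)|\,dr<\infty$.

For fixed $\varepsilon$ and $\theta$ we have $s=O(\min(r^q,r^{-k}))$. Together with the regularity in Section 2, this shows that $X$ is $C^1$ in time and smooth in space, with bounded derivatives, and justifies differentiation under the integral. By (2.1),
$$\dot{\mathcal V}=\int j\cdot\partial_tX+\int\mathsf A:S+\int\nabla\operatorname{div}X\cdot\nabla\rho-\int\Pi\operatorname{div}X.\tag{4.5}$$

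**Lemma 4.1.** Let $\mathsf C=\frac12(\sigma+\tau)\,\mathrm{Id}-\nabla\xi$ and $H=b_1l-Dl$. Then $\mathsf C\ge0$ and $H\ge b_1(l-s)\ge0$. For small $\theta$,
$$\mathrm{Id}-\mathsf A\ge\omega_0\,\mathrm{Id}+\theta\int_0^\infty\omega\,\mathsf C\,d^\times r,\tag{4.6}$$
$$\operatorname{div}X\ge q(1-\omega_0)+\Gamma,\qquad\Gamma:=\theta\int_0^\infty H\,D\omega\,d^\times r.\tag{4.7}$$
In particular, $0\le\operatorname{div}X\le d$ and $0\le\mathrm{Id}-\mathsf A\le d\,\mathrm{Id}$.

*Proof.* Direct differentiation gives
$$r^2\nabla^2P\ge-(bP-DP)\,\mathrm{Id}+r^2\,\nabla P\otimes\nabla P/P.$$
By Cauchy–Schwarz the same inequality holds for $f$. It follows that $\nabla\xi\le\sigma\,\mathrm{Id}$, so $\mathsf C\ge0$. Also $H=\sigma+b_1(l-s)$.

The equation $\mathcal Lf=0$ reads $r^2\Delta\eta+(D-q)(D-b_1)\eta=0$. Dividing by $1+\eta$ gives
$$\operatorname{div}\xi=q\sigma+|\partial l|^2-DH.\tag{4.8}$$

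Since $\int_r^\infty\tau\,d^\times r'=l+\int_r^\infty(b_1s+\lambda|\partial l|^2)\,d^\times r'$, we have
$$r|\nabla\omega|\lesssim\theta\omega\Big(|\partial l|+\int_r^\infty\frac r{r'}\,|\partial l|(r')\,d^\times r'\Big).$$
Because $\omega$ is nondecreasing in $r$, Schur's test yields
$$\nabla X=\theta\int\omega\,\nabla\xi\,d^\times r+O\Big(\theta^2\int\omega|\partial l|^2\,d^\times r\Big).$$
Now use $\theta\int\omega\tau\,d^\times r=1-\omega_0$. For (4.6), the error is absorbed by $\frac12(\tau-\sigma)=\frac\lambda2|\partial l|^2$. For (4.7), insert (4.8), use $1-q\lambda-C\theta\ge0$, and integrate $-\omega DH$ by parts. The function $H$ vanishes at $r=0$ and $r=\infty$. ∎

## 5. The linear terms

The bounds in Lemma 4.1 leave no room for an error proportional to $G$. We must therefore absorb the first and third terms of (4.5) into $\mathrm{Id}-\mathsf A$.

Let $\mathbf v$ be either $v$ or $\tilde v$, and put $w=P_r*(\rho\mathbf v)/f$. Double integrals are taken with respect to $dx\,d^\times r$. Define
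$$\mathcal K(\mathbf v)=\int\omega_0\,\rho|\mathbf v|^2,\qquad\mathcal G(\mathbf v)=\theta\iint\omega\tau\rho|w|^2.$$

**Proposition 5.1.** For small $\theta$,
$$\int j\cdot\partial_tX\le\int\rho\,(\mathrm{Id}-\mathsf A)(v,v)-\tfrac12\mathcal K(v),\tag{5.1}$$
$$\Big|\int\nabla\operatorname{div}X\cdot\nabla\rho\Big|\le C\sqrt\theta\,\big(\mathcal K(\tilde v)+\mathcal G(\tilde v)\big)\le\tfrac12\int\rho\,(\mathrm{Id}-\mathsf A)(\tilde v,\tilde v).\tag{5.2}$$

*Proof.* Steps 1–4 apply to both choices of $\mathbf v$. Set
$$\mathcal D=\iint\omega f|\partial w|^2,\qquad\mathcal H=\theta\iint\omega z(f+\rho)|w|^2.$$
We use two simple facts:
$$f|w|^2\le P_r*(\rho|\mathbf v|^2),\qquad\int\rho\,h\lesssim\int f\,h\quad\text{if }h\ge0\text{ and }r|\nabla h|\lesssim h.\tag{5.3}$$
They show in particular that $\mathcal H<\infty$.

**Step 1: $\mathcal D\lesssim\mathcal K+\mathcal H$.** Since $\mathcal Lf=\mathcal L(fw)=0$, we have $\mathcal L(f|w|^2)=2f|\partial w|^2$. Test this identity against $\omega\varphi$, where $\varphi=\chi(|\log r|/N)$. With $\mathcal L^*=r^2\Delta+D^2+bD$,
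$$2\iint\varphi\,\omega f|\partial w|^2=\iint f|w|^2\big[\varphi\,\mathcal L^*\omega+2D\varphi\,D\omega+\omega D^2\varphi+b\,\omega D\varphi\big].$$
The first two terms are $O(\mathcal H)$ by (4.1). The third tends to zero as $N\to\infty$. The last has upper limit at most $b\mathcal K$, by (5.3): $D\varphi$ is positive only for $r\le e^{-N}$, and $\omega\to\omega_0$ uniformly as $r\to0$.

**Step 2: higher derivatives.** Fix an integer $n$ with $2n\ge b+d+2$. Define
$$\mathfrak d(x,r)=\sum_{i=1}^{2n+2}\ \sup_{|y-x|\le r}|\partial^iw(y,r)|,$$
$$\mathfrak e(x,r)=\mathfrak d(x,r)+\int_0^\infty\min\big\{(r'/r)^{b+2},\,r/r'\big\}\,\mathfrak d(x,r')\,d^\times r'.$$
We claim that
$$\iint\omega(f+\rho)\,\mathfrak e^2\lesssim\mathcal D.\tag{5.4}$$

The function $w$ solves $\mathcal Lw+2\,\partial\log f\cdot\partial w=0$. After rescaling by $r$, this equation is locally uniformly elliptic, with uniformly smooth coefficients and no zeroth-order term. Interior estimates give
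$$\mathfrak d(x,r)^2\lesssim r^{-d}\int_{r/2}^{2r}\int_{B(x,2r)}|\partial w|^2\,dy\,d^\times r'.$$
For $0\le r\le r'$ we have $P_r*P_{r'}\lesssim P_{r'}$. With the convention $f(\cdot,0)=\rho$, it follows that
$$\int f(x,r)\,(\omega\mathfrak d^2)(x,r')\,dx\lesssim\int_{r'/2}^{2r'}\!\!\int\omega f|\partial w|^2\qquad(0\le r\le r').$$
Now apply Cauchy–Schwarz in the definition of $\mathfrak e$. For $r'\ge r$ use $\omega(r)\le\omega(r')$. For $r'\le r$ use $\omega(r)\le(r/r')\,\omega(r')$ and $f(r)\le(r/r')^bf(r')$. This proves (5.4).

**Step 3: $\mathcal H\lesssim\mathcal G+\theta\mathcal D$.** Multiply $z\le Dz+\tau/\lambda$ by $\omega|w|^2$ and integrate in $r$, for fixed $x$. The boundary terms vanish because $w(x,\cdot)$ is bounded. Since $D\omega\ge0$, Young's inequality gives
$$\int\omega z|w|^2\,d^\times r\lesssim\int\omega\tau|w|^2\,d^\times r+\int\omega\,\mathfrak d^2\,d^\times r.$$
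By (5.4), this bounds the part of $\mathcal H$ containing $\rho$.

For the part containing $f$, write $f(x)=\int P_r(x-y)\rho(y)\,dy$ and let $L=r+|x-y|$. Join $(x,r)$ to $(y,r)$ through a height in $[L,2L]$, and average over that height. This gives
$$|w(x,r)|^2\lesssim|w(y,r)|^2+\int_r^{2L}\frac{r'}r\,\big(\mathfrak d(x,r')^2+\mathfrak d(y,r')^2\big)\,d^\times r'.$$
In this range $P_r(x-y)\approx(r/r')^bP_{r'}(x-y)$ and $\omega(x,r)\le\omega(x,r')$. By (4.3),
$$\iint\omega zf|w|^2\lesssim\iint\omega z\rho|w|^2+\iint\omega(f+\rho)\,\mathfrak d^2,$$
which proves the claim. Combining it with Step 1, we obtain for small $\theta$
$$\mathcal D+\mathcal H\lesssim\mathcal K+\mathcal G.\tag{5.5}$$

Put $\mathcal R=\sqrt\theta\,(\mathcal K+\mathcal G)$. By (5.4), (5.5) and Cauchy–Schwarz,
$$\theta\iint\omega s(f+\rho)\,(|w|+\mathfrak e)(\mathfrak e+\theta|w|)\lesssim\mathcal R.\tag{5.6}$$

**Step 4: replacing $\mathbf v$ by $w$.** For a field $\Phi(x,r)$, write $[\Phi]=\sum_{i\le2n}r^i|\nabla^i\Phi|$. We claim that
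$$[\Phi]\lesssim\omega s(|w|+\mathfrak e)\quad\Longrightarrow\quad\theta\iint\rho\,\Phi\cdot(\mathbf v-w)=O(\mathcal R).\tag{5.7}$$

Fix $r$. Let $c_0=1$ and $(4i^2+2bi)\,c_i=-c_{i-1}$. For $\psi\in C_c^\infty(\mathbb R^d)$, set
$$T_{r'}\psi=-b^{-1}\mathcal L^*\Big[\chi(2r'/r)\sum_{i<n}c_i\,r'^{2i}\Delta^i\psi\Big],$$
where $\mathcal L^*$ acts in $(x,r')$. The sum telescopes under $\mathcal L^*$. Hence $T_{r'}$ is a polynomial of degree at most $n$ in $r^2\Delta$, whose coefficients are $O((r'/r)^{2n})$ and vanish for $r'>r$. For $h\in L^1$, Green's formula gives
$$\int\psi\,h=\int_0^r\!\!\int(P_{r'}*h)\,T_{r'}\psi\,dx\,d^\times r'.$$

Apply this with $h=\rho\mathbf v$ and with $h=\rho$. For compactly supported $\Phi$ we obtain
$$\int\rho\,\Phi\cdot(\mathbf v-w(r))=\int_0^r\!\!\int f(r')\big[w(r')\cdot T_{r'}\Phi-T_{r'}(\Phi\cdot w(r))\big]\,dx\,d^\times r'.$$
The bracket is bounded by $C(r'/r)^{2n}[\Phi]\big(\mathfrak d(r)+\int_{r'}^r\mathfrak d\,d^\times r''\big)$. Also $f(r')\le(r/r')^df(r)$. So the whole expression is $O\big(\int f\,[\Phi]\,\mathfrak e\,dx\big)$. A spatial cutoff removes the support assumption, and (5.6) gives (5.7).

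Since $\mathsf C\ge0$, we have $\mathsf C(\mathbf v,\mathbf v)\ge\mathsf C(w,w)+2\mathsf C(w,\mathbf v-w)$. By (4.6), and (5.7) with $\Phi=\omega\mathsf Cw$,
$$\int\rho\,(\mathrm{Id}-\mathsf A)(\mathbf v,\mathbf v)\ge\mathcal K+\tfrac12\mathcal G-\theta\iint\omega\rho\,\nabla\xi(w,w)-C\mathcal R.\tag{5.8}$$

**Step 5: the case $\mathbf v=v$.** The continuity equation gives $\partial_tl=-w\cdot\nabla l-s\operatorname{div}w$. Consequently
$$\partial_t\xi=-(\nabla\xi)w+O(s\mathfrak d),\qquad[\partial_t\xi]+[r\partial_t\tau]\lesssim s(|w|+\mathfrak d),$$
and
$$[\xi\,\partial_t\omega]\lesssim\theta\omega s\int_r^\infty\frac r{r'}\,(|w|+\mathfrak d)(r')\,d^\times r'\lesssim\theta\omega s(|w|+\mathfrak e).$$
Apply (5.7) to $\Phi=\partial_t(\omega\xi)$, and then (5.6). This gives
$$\int j\cdot\partial_tX=-\theta\iint\omega\rho\,\nabla\xi(w,w)+O(\mathcal R).$$
Comparison with (5.8) proves (5.1).

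**Step 6: the case $\mathbf v=\tilde v$.** Now $w=\nabla\log f$, so
$$r|w|\lesssim1,\qquad\xi=-r^2sw,\qquad\nabla s=s(1-s)w.$$
The field $\Phi=\nabla\operatorname{div}(\omega\xi)$ satisfies the hypothesis of (5.7). Moreover,
$$|\Phi|+\omega|(\nabla\xi)w|\lesssim\omega s\,\big(\mathfrak d+\theta|w|+r|w|^2\big).\tag{5.9}$$

Since $fw=\nabla f$, integration by parts in $x$ gives
$$\int\omega f\,r^2|w|^4\lesssim\int\omega f\,r|w|^2|\partial w|+\theta\int\omega zf|w|^2.$$
Hence $\iint\omega f\,r^2|w|^4\lesssim\mathcal D+\mathcal H$. The same bound holds with $\rho$ in place of $f$, because $r|w(y)|^2\lesssim r|w(x)|^2+\mathfrak d(x)$ for $|x-y|\le r$.

By (5.5)–(5.7), (5.9) and Cauchy–Schwarz, both $\int\nabla\operatorname{div}X\cdot\nabla\rho$ and $\theta\iint\omega\rho\,\nabla\xi(w,w)$ are $O(\mathcal R)$. Together with (5.8), this proves (5.2). ∎

From now on $\mathcal K=\mathcal K(v)$. Combining (2.2), (4.5) and Proposition 5.1 gives
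$$\dot{\mathcal V}\le4G-\tfrac12\mathcal K-2\int\omega_0|\nabla a|^2-c_p\int a^{p+1}\operatorname{div}X+o(1).\tag{5.10}$$

## 6. Proof of Theorem 2

Let $h^*$ denote the centered Hardy–Littlewood maximal function of $h$. Put $\mathcal N=\int\omega_0\,a^{p+1}$.

**Proposition 6.1.** For small $\theta$,
$$\dot{\mathcal V}\le8E-\tfrac12\mathcal K-c_p\mathcal N+o(1).$$

*Proof.* For any $r$, the inequalities $H\ge l-s\ge0$ and $\tau\ge-Dl$ give
$$\Gamma\ge\theta^2\omega_0\int_r^\infty(l-s)(-Dl)\,d^\times r'\ge\tfrac12\theta^2\omega_0\,(l(r)-1)_+^2.$$
Hence $\Gamma\ge(q+1)\omega_0$ outside the set
$$\Omega=\{x:\ \sup_r\eta(x,r)\le\Lambda\},\qquad\Lambda=e^{C/\theta}.$$
By (4.7), $\operatorname{div}X\ge q+\omega_0-(q+1)\,\omega_01_\Omega$. In view of (2.3) and (5.10), it suffices to prove
$$\int_\Omega\omega_0\,a^{p+1}\lesssim\Lambda^CR^{-2k/q}\int\omega_0|\nabla a|^2,\tag{6.1}$$
because the coefficient on the right tends to zero with $\theta$.

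Let $x\in\Omega$. Comparing $a(x)$ with its average on $B(x,r)$ gives, for every $r$,
$$a(x)\lesssim r\,|\nabla a|^*(x)+(\Lambda R^{-k})^{1/2}r^{-q/2}.$$
Optimizing in $r$, as in Hedberg's argument [H], yields
$$a(x)^{p+1}\lesssim(\Lambda R^{-k})^{2/q}\,\big(|\nabla a|^*(x)\big)^2.\tag{6.2}$$

To insert the weight, fix $r$ and put
$$N(y)=\sup_{r'\le r}\,(r/r')^{q/2}\eta(y,r')\lesssim\int_0^r(r/r')^{q/2}\eta(y,r')\,d^\times r'.$$
The average of $\eta(\cdot,r')$ over $B(x,r)$ is $O((r'/r)^q\Lambda)$. So the average of $N$ is $O(\Lambda)$. Also $\int_0^rs(y,r')\,d^\times r'\lesssim\log(2+N(y))$. For $y\in B(x,r)$ and small $\theta$ it follows that
$$\omega_0(x)\lesssim\omega(y,r)\le\omega_0(y)\,(2+N(y))^{1/2}.$$
Hölder's inequality now gives
$$\omega_0(x)^{1/2}\,|\nabla a|^*(x)\lesssim\Lambda^{1/4}\Big[\big((\omega_0^{1/2}|\nabla a|)^{4/3}\big)^*(x)\Big]^{3/4}.$$
Together with (6.2) and the maximal theorem in $L^{3/2}$, this proves (6.1). ∎

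It remains to control $\mathcal V$ by $\mathcal K$ and $\mathcal N$. Fix $\mu\in(0,1)$, and set $\gamma=2+\mu(p-1)$ and $Y=1+\int a^\gamma$. If $s_c<1$, choose $\mu$ so that $\gamma>d(p-1)/2$.

Since $\eta\lesssim R^k\min(r^{-k},r^q\rho^*)$, we have
$$\omega_0^{-1}\le\big(R(2+\rho^*)\big)^{C\theta}.$$
Jensen's inequality and the maximal theorem in $L^{\gamma/2}$ then give $\int\rho\,\omega_0^{-m}\lesssim(RY)^{C\theta}$ for each fixed $m>0$ and small $\theta$. By Hölder's inequality,
$$\int a^\gamma\le\mathcal N^\mu\Big(\int\rho\,\omega_0^{-\mu/(1-\mu)}\Big)^{1-\mu}.$$
For small $\theta$ we conclude that
$$Y\lesssim R^{C\theta}(1+\mathcal N),\qquad\int\rho/\omega_0\le C_\theta(1+\mathcal N)^{1/3}.\tag{6.3}$$

By (4.4) and Cauchy–Schwarz, $|\mathcal V|\le C_\theta(1+\mathcal N)^{1/6}\mathcal K^{1/2}$. Proposition 6.1 therefore yields
$$\dot{\mathcal V}\le8E-c_\theta\min\big(\mathcal V^2,|\mathcal V|^{3/2}\big)+o(1).\tag{6.4}$$

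Take $b=d+3$ and fix a small $\theta$. If $E<0$, then for small $\varepsilon$
$$|I_0|\le\int_{\mathbb R}\frac{dy}{7|E|+c_\theta\min(y^2,|y|^{3/2})}\le C\big(|E|^{-1/2}+|E|^{-1/3}\big).$$
Since $I_0\subset I$ was arbitrary, Theorem 2 follows. ∎

## 7. Proof of Theorem 3

We have scaled so that $M=M(Q)$, and thus $E\le E(Q)$. The sharp Gagliardo–Nirenberg inequality and its equality case imply $G(t)>\|\nabla Q\|_2^2$ on $I$. By Pohozaev's identity,
$$\delta(t):=d\int\Pi-4G=\big(d(p-1)-4\big)\big(G-\|\nabla Q\|_2^2\big)+2d(p-1)\big(E(Q)-E\big)>0.$$
In this section $C_0$ denotes constants depending only on $d$ and $p$. Put $\iota=R^{-\theta/2}$, and note that $\iota\log R\to0$ as $\theta\to0$.

### 7.1. Below the threshold

**Lemma 7.1.** Given $\beta>0$, take $b$ large and then $\theta$ small. If $\int_{B(x,\sqrt R)}\rho\ge\exp(-\theta^{-3/4})$, then
$$\omega(x,\sqrt R)\le2\iota,\qquad\operatorname{tr}(\mathrm{Id}-\mathsf A)(x)\le\beta.$$

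*Proof.* For $\sqrt R\le r\le R$ we have $l\ge k\log(R/r)-C\theta^{-3/4}$. The first assertion follows from $\omega\le e^{-\theta l}$.

In the same range, $\omega\ge e^{-C\theta}(r/R)^{\theta(b+d+2)}$. Using $H\ge b_1(l-1)$ and integrating by parts, we obtain
$$\Gamma\ge\theta b_1k\int_{\sqrt R}^R(\omega-2\iota)\,d^\times r-C\theta^{1/4}.$$
As $\theta\to0$, the right side has lower limit at least $b_1k/(b+d+2)$, uniformly in $x$. This number tends to $k$ as $b\to\infty$. Now use (4.7) and $q+k=d$. ∎

We distinguish two cases according to the size of $G$.

Suppose $G\le\exp(\theta^{-2/3})$. Let $\Omega'$ be the set where the hypothesis of Lemma 7.1 fails. Every unit cube meeting $\Omega'$ has mass less than $\exp(-\theta^{-3/4})$. The Gagliardo–Nirenberg inequality on these cubes gives
$$\int_{\Omega'}a^{p+1}\lesssim\exp\big(-c\theta^{-3/4}+C\theta^{-2/3}\big),$$
which tends to zero with $\theta$. By (5.10) and Lemma 7.1, $\dot{\mathcal V}\le-\delta+C_0\beta(1+\delta)$.

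Suppose instead $G\ge\exp(\theta^{-2/3})$. Since $\gamma>d(p-1)/2$, we have $\|u\|_{p+1}^{p+1}\lesssim\|u\|_\gamma^CG^{1-c}$. With $E\le E(Q)$, this gives $G\lesssim Y^C$. By (6.3),
$$1+\mathcal N\gtrsim\exp\big(c\theta^{-2/3}-C\theta^{-1/2}\big).$$
Proposition 6.1 then gives $\dot{\mathcal V}\le-1$ for small $\theta$.

For small $\beta$, the two cases together show that
$$\dot{\mathcal V}\le-\tfrac12\min(\delta,1)\quad\text{whenever }\delta\ge C_0\beta.\tag{7.1}$$

If $E<E(Q)$, then $\inf\delta>0$, and we choose $\beta$ so that (7.1) always applies. With (6.4) this gives $\dot{\mathcal V}\le-c(1+|\mathcal V|^{3/2})$, so $I$ is bounded.

### 7.2. At the threshold

Let $E=E(Q)$. By time reversal it suffices to consider $[0,\infty)\subset I$. We use two results from the modulation and uniqueness analysis of [CFR] (see [DR] for $d=p=3$). Neither requires symmetry or finite variance.

**(M)** When $\delta(t)$ is small, there are $C^1$ parameters $x(t),\vartheta(t)$ with
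$$\|u(t)-e^{i\vartheta(t)}Q(\cdot-x(t))\|_{H^1}+|\dot x(t)|\le C_0\,\delta(t).$$

**(U)** If $\int_t^\infty\delta$ decays exponentially, then $u$ converges exponentially to a standing wave. Since $G>\|\nabla Q\|_2^2$, it then equals $Q^+$ up to symmetries.

**Lemma 7.2.** There is $\delta_1=\delta_1(d,p)\in(0,1)$ with the following properties.

1. If $\delta\le\delta_1$ on $[t_1,t_2]$, then $\int_{t_1}^{t_2}\delta\le C_0\big(\delta(t_1)+\delta(t_2)\big)$.
2. If $\beta$ is small and $b,\theta$ are chosen as in Lemma 7.1, with $\theta$ sufficiently small, then $\dot{\mathcal V}\le-\delta/2+C\iota$ whenever $\delta\le\delta_1$.

*Proof.* At a given time, translate and rotate so that $u=Q+h$ with $\|h\|_{H^1}\le C_0\delta$. We have $|\nabla Q|\le C_0Q$ and $|\operatorname{Im}h|/|u|\le2|h|/Q$. Therefore
$$\int\rho|v|^2\le C_0\delta^2,\qquad\|j\|_1\le C_0\delta,\tag{7.2}$$
both before and after convolution.

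Let $T[u]=4\operatorname{Re}(\nabla u\otimes\nabla\bar u)-c_p|u|^{p+1}\mathrm{Id}$. Then $\int\operatorname{tr}T[u]=-\delta$ and $\int T[Q]=0$. Suppose a matrix field satisfies $|\mathsf B|\le C_0$ everywhere and $|\mathsf B|\le\beta'$ on $B(0,L)$. The exponential decay of $Q$ gives
$$\Big|\int\mathsf B:(T[u]-T[Q])\Big|\le C_0\big(\beta'+e^{-L/2}+\delta\big)\delta.\tag{7.3}$$

(1) Let $Z=x\,\chi(|x|/L)$ and $\mathcal V_L=\int Z(x-x(t))\cdot j$, without convolution. Then
$$\dot{\mathcal V}_L=\int\nabla Z:T[u]-\int|u|^2\Delta\operatorname{div}Z-\int(\dot x\cdot\nabla Z)\cdot j.$$
The sum of the first two terms vanishes at $u=Q$. By (M), (7.2) and (7.3),
$$\dot{\mathcal V}_L\le-\delta+C_0\big(e^{-L/2}+\delta\big)\delta\le-\delta/2$$
for a fixed large $L$ and small $\delta_1$. Integrate, and use $|\mathcal V_L|\le C_0L\delta$.

(2) Lemma 7.1 applies at every point of $B(0,\sqrt R/2)$. We estimate the terms of (4.5). The first is at most $C_0\delta^2$, by (5.1) and (7.2).

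Let $\mathsf A_0=\theta\operatorname{Sym}\int_{\sqrt R}^\infty\nabla(\omega\xi)(0,r)\,d^\times r$. We have $|\nabla(\omega\xi)|\lesssim\omega s$ and $|\nabla^2(\omega\xi)|\lesssim1/r$. By (4.2), $|\mathsf A_0|\lesssim1$, and $|\mathsf A-\mathsf A_0|\lesssim\iota+|x|/\sqrt R$ on $B(0,\sqrt R/2)$. Up to $o(1)$, the second and fourth terms of (4.5) add up to
$$\int\mathsf A:T[u]=-\delta+\int(\mathsf A-\mathrm{Id}):(T[u]-T[Q])+\int(\mathsf A-\mathsf A_0):T[Q].$$
By (7.3), this is at most $-\delta+C_0(\beta+\delta)\delta+C\iota$.

For the third term we use (5.2). Scales $r\ge\sqrt R$ contribute $O(1/R)$ to $\mathcal G(\tilde v)$, because $r|w|\lesssim1$. For smaller scales, use (5.3), (4.3) and (4.2) in turn. This gives
$$\mathcal K(\tilde v)+\mathcal G(\tilde v)\lesssim\frac1R+\int\omega(x,\sqrt R)\,|\nabla a|^2\,dx\lesssim\iota+\delta^2+o(1).$$
Thanks to the factor $\sqrt\theta$ in (5.2), the third term is at most $\iota+\delta^2$. Adding these estimates proves (2). ∎

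Choose $\beta\ll\delta_1$, then $b$, then $\theta$. Call a bounded component $(t_1,t_2)$ of $\{\delta<\delta_1\}$, with $\delta(t_1)=\delta(t_2)=\delta_1$, *deep* if $\delta$ takes a value below $\delta_1/2$ on it. We claim that $\mathcal V$ drops by a fixed amount across every deep component contained in $I_0$.

On such a component, $u$ is bounded in $H^1$ and $\partial_tu$ is bounded in $H^{-1}$. Hence $u$ is uniformly Hölder continuous in $L^{p+1}$. By energy conservation, $\delta$ is uniformly Hölder continuous too. Thus $\int\delta\,1_{\{\delta\ge\delta_1/2\}}\ge c_1$ over the component, with $c_1=c_1(d,p)>0$.

Next, any interval $[s_1,s_2]$ on which $R^{-2}\le\delta\le\delta_1$ has length $O(\log R)$. Indeed, by Lemma 7.2(1), the function $\psi(y)=\int_{s_1+y}^{s_2-y}\delta$ satisfies $\psi(0)\le C_0$ and $\psi\le-C_0\psi'$, so it decays exponentially.

If $\delta$ reaches $R^{-2}$ on the component, let $t_1'\le t_2'$ be the first and last such times. By (4.4) and (7.2), $|\mathcal V(t_i')|\lesssim1/R$. Apply Lemma 7.2(2) on $[t_1,t_1']$ and $[t_2',t_2]$. If $\delta$ does not reach $R^{-2}$, apply it on the whole component. In both cases,
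$$\mathcal V(t_2)-\mathcal V(t_1)\le-\tfrac12c_1+C\iota\log R+C/R\le-\tfrac14c_1$$
for small $\theta$. This proves the claim.

Now suppose $1\le T_0<T$ and $\delta(T_0),\delta(T)\ge\delta_1$. Take $I_0=[0,T+1]$. The superlinear inequality (6.4) bounds $|\mathcal V|$ on $[1,T]$, independently of $T$ and of small $\varepsilon$. Outside the deep components, (7.1) gives $\dot{\mathcal V}\le-\delta_1/4$ on $[T_0,T]$. So both the number of deep components in $[T_0,T]$ and the measure of their complement are bounded independently of $T$.

Each deep component has finite length, so such times $T$ cannot be arbitrarily large. Hence $\delta<\delta_1$ for all large $t$.

Lemma 7.2(1) now gives $\int^\infty\delta<\infty$, so $\delta\to0$ along a sequence of times. Applying it again gives $\int_t^\infty\delta\le C_0\delta(t)$. Thus $\int_t^\infty\delta$ decays exponentially, and (U) shows that $u=Q^+$ up to symmetries. ∎

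## References

[AGS] L. Ambrosio, N. Gigli, G. Savaré, *Gradient Flows in Metric Spaces and in the Space of Probability Measures*, 2nd ed., Birkhäuser, 2008.

[CS] L. Caffarelli, L. Silvestre, An extension problem related to the fractional Laplacian, *Comm. PDE* 32 (2007).

[CFR] L. Campos, L. G. Farah, S. Roudenko, Threshold solutions for the nonlinear Schrödinger equation, *Rev. Mat. Iberoam.* 38 (2022); arXiv:2010.14434.

[DWZ] D. Du, Y. Wu, K. Zhang, On blow-up criterion for the nonlinear Schrödinger equation, *Discrete Contin. Dyn. Syst.* 36 (2016).

[DR] T. Duyckaerts, S. Roudenko, Threshold solutions for the focusing 3D cubic Schrödinger equation, *Rev. Mat. Iberoam.* 26 (2010).

[G] R. Glassey, On the blowing up of solutions to the Cauchy problem for nonlinear Schrödinger equations, *J. Math. Phys.* 18 (1977).

[GI] S. Gustafson, T. Inui, Blow-up or grow-up for the threshold solutions to the nonlinear Schrödinger equation, *Dyn. PDE* 20 (2023).

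[H] L. I. Hedberg, On certain convolution inequalities, *Proc. AMS* 36 (1972).

[HR] J. Holmer, S. Roudenko, Divergence of infinite-variance nonradial solutions to the 3D NLS equation, *Comm. PDE* 35 (2010).

[LY] B. Liu, B. Yang, Finite-time blowup for focusing nonlinear Schrödinger equations with $0<s_c\le1/2$, arXiv:2612.14554.

[MR] F. Merle, P. Raphaël, The blow-up dynamic and upper bound on the blow-up rate for critical nonlinear Schrödinger equation, *Ann. of Math.* 161 (2005).

[OT1] T. Ogawa, Y. Tsutsumi, Blow-up of $H^1$ solution for the nonlinear Schrödinger equation, *J. Differential Equations* 92 (1991).

[OT2] T. Ogawa, Y. Tsutsumi, Blow-up of $H^1$ solutions for the one-dimensional nonlinear Schrödinger equation with critical power nonlinearity, *Proc. AMS* 111 (1991).

[Y] B. Yang, Finite-time blowup for the 3D focusing cubic nonlinear Schrödinger equation, arXiv:2611.40675.

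[Z] T. Zhou, Threshold solutions for the focusing generalized Hartree equations, arXiv preprint, 2022.
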